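\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Imag}{Im}

\title{Agnostic Online Learning of Halfspaces in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online classification in $\R^n$ when an adversary chooses both the points and the labels, and the learner competes with the best halfspace of margin $\gamma$. For $\gamma\le 1/n$, the known algorithms take time exponential in $n$. We give a learner whose regret after $T$ rounds is at most $\varepsilon T+B$ and whose time per round is at most $B$, where $B=(1/\gamma)^{\widetilde O(n^{4/5}/\varepsilon^2)}$. On the Boolean cube, it competes under the zero-one loss with all halfspaces of polynomial integer weight in time $2^{\widetilde O(n^{4/5})}$, for fixed $\varepsilon$. The learner routes the points through a tree of shrinking ellipsoids, which cuts the sequence into pseudorandom blocks. If many points of a block lie near an unknown hyperplane, then a random guess at its normal vector can be debiased using that block alone, without labels. The method extends to functions of several halfspaces and to adversarial contextual bandits with linear policies.
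\end{abstract}

\section{Introduction}\label{sec:intro}

Linear classification is one of the oldest problems in online learning. When some halfspace labels the whole sequence correctly, it can be learned efficiently. In the agnostic version, the labels are arbitrary, and the learner must make almost as few mistakes as the best halfspace in hindsight. Ben-David et al. (2009) showed that this is possible for halfspaces with a margin $\gamma$ if computation is unlimited. Polynomial time is not expected, even for independent examples (Daniely, 2016; Tiegel, 2023). What remains is to decide whether one can do substantially better than exhaustive search.

Two general algorithms are available. Exponential weights over a net of the sphere takes time $(C/\gamma)^n$. Regression on polynomial features takes time $\exp(\widetilde O(1/\gamma))$ (Kalai et al., 2008; Shalev-Shwartz et al., 2011). Both are exponential in $n$ once $\gamma\le 1/n$, which is the order of the margin of a majority function. No other fixed set of features removes the difficulty, because approximating all majorities of literals pointwise requires $2^{\Omega(n)}$ features (Sherstov, 2011). Faster online algorithms restrict the labels (Diakonikolas et al., 2024), or assume random points and an optimization oracle (Buzaglo and Hazan, 2026).

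For independent examples, there has been recent progress. Alman et al. (2026) learn functions of a fixed number of halfspaces in time $2^{\widetilde O(\sqrt n)}$ when the labels are noiseless. In the work closest to ours, Esfandiari and Hajiaghayi (2026) learn halfspaces and their compositions agnostically, under any distribution on the cube, in time $2^{O(n/\log\log n)}$. Such results do not transfer automatically to adversarial sequences. Online learning can be computationally harder than learning from independent examples (Blum, 1994; Hazan and Koren, 2016). We know of no earlier agnostic online learner that runs in time $2^{o(n)}$, even for weights in $\{-1,0,1\}$.

In this paper, we give such a learner. At fixed accuracy, it replaces the exponent $n$ of exhaustive search by $\widetilde O(n^{4/5})$. It builds its features from the unlabeled points as they arrive. First, it sends each point down a tree of ellipsoids until the point passes certain quadratic tests. Each failed test places the point in a much smaller ellipsoid, so the tree is small. The points that pass form blocks whose moments resemble those of a Gaussian sample. Next, suppose that we have an approximation to the best halfspace. If few points of a block are close to its boundary, then a polynomial of moderate degree classifies the block. If many are close, then the empirical characteristic function of the block is large at a multiple of the normal vector, and we use this to halve the approximation error. The second case can occur only $O(\log(1/\gamma))$ times at each node, in whatever order the points arrive. We call the procedure Route, Guess and Debias (RGD).

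Section \ref{sec:model} states the problem. Section \ref{sec:main} describes RGD, gives its guarantees, and extends them to bandit feedback. Section \ref{sec:conclusion} lists what is left open. All proofs are in the Appendix.

\section{The model set-up}\label{sec:model}

In round $t$, an adversary chooses a point $x_t$ in the Euclidean unit ball of $\R^n$ and a label $y_t\in\{-1,1\}$. The choice may depend on the earlier predictions. The learner sees $x_t$, makes a randomized prediction $\widehat y_t$, and then sees $y_t$. The benchmark is
\[
\opt_\gamma=\min_{|w|=1}\#\{t\le T:\ y_t\ip{w}{x_t}<\gamma\},
\]
and the regret is $\#\{t\le T:\widehat y_t\ne y_t\}-\opt_\gamma$. Thresholds are included by appending a constant coordinate. Some precision parameter is necessary, since thresholds on the real line cannot be learned online without one.

On the cube, this benchmark covers the ordinary zero-one loss. Consider $\sign(\ip{a}{x}-a_0)$ on $\{-1,1\}^n$, with integers $|a_j|\le W$. We may take $a_0$ to be a half-integer with $|a_0|\le nW+1/2$. After normalizing $(x,1)$ and $(a,-a_0)$, every point has margin at least
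\begin{equation}\label{eq:cube}
\gamma=1/(9n^{3/2}W).
\end{equation}
For this $\gamma$, the benchmark is at most the number of mistakes of the best such halfspace.

We count operations on real numbers at unit cost. These include elementary functions, symmetric eigendecompositions of polynomial size, and uniform and Gaussian draws. Matrices carry the Frobenius inner product and norm $\|\cdot\|_F$. The letter $C$ stands for absolute constants, which need not be equal.

\section{Subexponential-time online classification}\label{sec:main}

\subsection{Learning procedure}\label{sec:procedure}

Fix an accuracy $\varepsilon$ and a horizon $T$. The cost will be governed by
\[
L=n^{4/5}\varepsilon^{-2}(\log n)^2\log(1/\gamma).
\]
The tuning parameters are
\begin{gather*}
\lambda=n^{1/5},\qquad \tau=n^{-4/5},\qquad H=\lceil 16n\lambda^{-1}\log(8/\gamma)\rceil,\qquad N_0=n^4\lceil \exp(n^{2/5})\rceil,\\
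J=\lceil\log_2(4/\gamma)\rceil,\qquad S=\lceil 12C_0\varepsilon^{-1}\log n\rceil,\qquad D=\lceil C_1S\sqrt n\log n\rceil,
\end{gather*}
where $C_0$ is the constant in Theorem \ref{thm:debias} and $C_1$ is a large constant. We work with the perturbed points $z_t=x_t+(\gamma/2)\zeta_t$, where the $\zeta_t$ are independent and uniform in the unit ball. Thus $0<|z_t|\le2$ almost surely.

\paragraph{The tree.}
Each node has a positive definite matrix $A$, and every point that reaches it lies in the ellipsoid $\{z:z^\top Az\le n\}$. At that node, we write
\[
u=A^{1/2}z,\qquad \Phi(u)=uu^\top-I,
\]
so that $|u|^2\le n$. The root has $A=(n/4)I$.

A \emph{test} is a pair $(Q,k)$, where $Q$ is symmetric, $\|Q\|_F=1$, and the \emph{grade} $k$ is a positive integer. A point \emph{fails} the test if $\ip{\Phi(u)}{Q}\ge k\lambda$. In that case,
\begin{equation}\label{eq:fail}
0<u^\top(I-Q/2)u\le r,\qquad\text{where } r=n-(\tr Q+k\lambda)/2.
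\end{equation}
Hence no point can fail a test with $r\le0$. Every other test has a child node with matrix
\begin{equation}\label{eq:child}
A'=\frac{n-1}{r}A^{1/2}(I-Q/2)A^{1/2}+\frac14 I.
\end{equation}
By \eqref{eq:fail} and $|z|\le 2$, a point that fails the test satisfies $z^\top A'z\le n$. Note that $A\succeq I/4$ at every node.

A point starts at the root. If it fails an active test, it moves to the child of the first such test. Otherwise, the node \emph{accepts} it. The \emph{level} of a node is the sum of the grades on its path from the root. A point that reaches a level above $H$ is discarded.

\paragraph{Blocks and active tests.}
The points accepted by a node fill blocks $b=0,1,\ldots$ in order. Block $b$ is complete when it has $N=N_02^{\lfloor b/n^2\rfloor}$ points. The active tests depend only on the block being filled, and they are of two kinds.
\begin{itemize}
\item[(a)] Divide the block into $n^4$ segments of equal length. Before each segment except the first, form the operator $\Gamma=\sum\Phi(u)\otimes\Phi(u)$ on symmetric matrices, summing over the points already in the block. Let $(Q_j)$ be an orthonormal eigenbasis of $\Gamma$. The tests $(\pm Q_j,1)$ are active during that segment.
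\item[(b)] Put $\ell=12\log T$. When a point $u'$ is accepted, toss one coin for each $k\le n$, with success probability $\min(1,\ell e^k/N)$. On a success, the test $(u'u'^\top/|u'|^2,k)$ becomes active for the rest of the block. At most $2\ell e^k$ such tests of grade $k$ are allowed in a block, and further successes are ignored.
\end{itemize}

\paragraph{Debiasing.}
Write $\E_b$ for the average over the points $u$ of a complete block $b$. Let $P$ be the orthogonal projection onto the eigenspaces of $\E_b uu^\top$ with eigenvalues at most $2$. For $\vartheta\in\R^n$, define
\[
F(\vartheta)=\E_b\, e^{\ii\ip{\vartheta}{u}+\tau|u|^2/2},\qquad
G(\vartheta)=\E_b\, u\,e^{\ii\ip{\vartheta}{u}+\tau|u|^2/2},
\]
and
\begin{equation}\label{eq:debias}
\mathcal D_b(\vartheta)=\vartheta-(1-\tau)P\Imag\frac{G(\vartheta)}{F(\vartheta)}.
\end{equation}
If $F(\vartheta)=0$, we set $\mathcal D_b(\vartheta)=\vartheta$. The second term in \eqref{eq:debias} estimates the error of the guess $\vartheta$.

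Before the first round, draw lists $\mathcal G_1,\ldots,\mathcal G_J$, each with $\lceil4ne^{S^2/\tau}\rceil$ independent $N(0,\tau I)$ vectors. A \emph{script} of length $j\le J$ at a node is a sequence of triples $(b_l,s_l,g_l)$, $l\le j$, where $b_l$ is a block index, $s_l\in\{1,\ldots,S\}$, and $g_l\in\mathcal G_l$. With $\sigma_l=2^{1-l}$, it defines the estimates
\begin{equation}\label{eq:script}
\widehat w_0=0,\qquad
\widehat w_l=\frac{\sigma_{l-1}}{s_l}\,\mathcal D_{b_l}\Big(\frac{s_l\widehat w_{l-1}}{\sigma_{l-1}}+g_l\Big).
\end{equation}

\paragraph{Features.}
There is one feature for each node of level at most $H$, block index $b$, script that uses only blocks before $b$, and monomial of degree at most $D$ in $n+1$ variables. In round $t$, the feature is zero unless $z_t$ is accepted into block $b$ of that node. In that case, it is the value of the monomial at
\begin{equation}\label{eq:psi}
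\psi=\frac{1}{3\sqrt n}\Big(\mathrm{clip}\big(\ip{\widehat w_j}{u}/\sigma_j\big),\ u\Big),
\end{equation}
where $j$ is the length of the script and $\mathrm{clip}$ truncates to $[-2\sqrt n,2\sqrt n]$. Let $\varphi_t$ be the vector of all features. Its entries lie in $[-1,1]$, and it depends only on $x_1,\ldots,x_t$ and internal randomness. Algorithm \ref{alg:rgd} collects the steps.

\begin{algorithm}[ht]
\caption{Round $t$ of RGD, with step size $\eta$ and $\beta_1=0$.}\label{alg:rgd}
\begin{algorithmic}
\State \textbf{Step 1} Perturb $x_t$ and route $z_t$ through the tree. Update the tests of the node that accepts it.
\State \textbf{Step 2} At that node, evaluate \eqref{eq:script} for all scripts that use earlier blocks, and form $\varphi_t$.
\State \textbf{Step 3} Predict a random sign whose mean is $\ip{\beta_t}{\varphi_t}$ truncated to $[-1,1]$.
\State \textbf{Step 4} Observe $y_t$ and set $\beta_{t+1}=\beta_t-\eta\sign(\ip{\beta_t}{\varphi_t}-y_t)\varphi_t$.
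\end{algorithmic}
\end{algorithm}

\begin{remark}
The ingredients have several precedents. Andoni and Razenshteyn (2015) split a point set into dense clusters and a pseudorandom remainder, and Diakonikolas et al. (2026) partition Gaussian space by searching for moment discrepancies. Dunagan and Vempala (2004) use a volume potential for outlier removal. Rule (a) is an instance of approachability (Blackwell, 1956). The correction \eqref{eq:debias} is related to the Stein identity used in non-Gaussian component analysis (Blanchard et al., 2006) and to Fourier PCA (Goyal et al., 2014). Alman et al. (2026) use a Gaussian guess that is slightly correlated with the normal vector. Our contributions are the analysis of \eqref{eq:debias} without a model for the data, and a construction that makes its hypotheses hold on an arbitrary sequence.
\end{remark}

\subsection{Theoretical results}

We work in the following range of parameters.

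\begin{assumption}\label{ass}
$n\ge n_0$ for an absolute constant $n_0$, $\ n^{-1/11}\le\varepsilon\le1/2$, and $2^{-n}\le\gamma\le1/2$.
\end{assumption}

\begin{remark}
Assumption \ref{ass} does not restrict the points or the labels. It can always be met by padding the points with zero coordinates.
\end{remark}

Let $K=\sqrt{2\lambda n}$. We call a complete block \emph{regular} if, for independent uniform draws $u,u'$ from it,
\begin{align}
\E_b\ip{\Phi(u)}{Q}^2&\le2\lambda^2\|Q\|_F^2&&\text{for every symmetric }Q,\label{eq:R1}\\
\PP_b(|\ip{u}{u'}|\ge kK)&\le3e^{-k}&&\text{for every integer }k\ge1.\label{eq:R2}
\end{align}
Theorem \ref{thm:tree} says that the tree is small and that its blocks are regular. Theorem \ref{thm:debias} says that regularity suffices for debiasing.

\begin{theorem}\label{thm:tree}
Under Assumption \ref{ass}, let $n\le T\le\exp(n^4)$ and fix $x_1,\ldots,x_T$.
\begin{itemize}
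\item[(i)] The nodes of level at most $H$ can be indexed by a fixed set of size $2n^{16H}$, and each has at most $n^7$ blocks.
\item[(ii)] Each point is discarded with probability at most $2^{-n}$.
\item[(iii)] With probability at least $1-2T^{-2}$, every complete block is regular.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:debias}
There is an absolute constant $C_0\ge1$ such that the following holds for $n\ge n_0$. Let $b$ be a regular block, and suppose that $\theta\in\R^n$ satisfies
\[
|\E_b e^{\ii\ip{\theta}{u}}|\ge\alpha\ge C_0n^{-1/10}.
\]
Then, for every $\theta_0\in\R^n$ and $g\sim N(0,\tau I)$,
\[
\PP\big(|\mathcal D_b(\theta_0+g)-\theta|\le C_0/\alpha\big)\ge\tfrac14\exp\big(-|\theta-\theta_0|^2/\tau\big).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:debias} is the source of the saving. By a volume argument, a blind guess halves the distance to an unknown vector with probability at most $2^{-n}$ in the worst case. A debiased guess does so with probability $\exp(-O(n^{4/5}))$ when $\alpha$ is constant and $|\theta-\theta_0|$ is a large constant. The guess itself has error about $\sqrt{\tau n}=n^{1/10}$, and the correction removes all but a bounded part of it.
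\end{remark}

Together, these results show that the features approximate every halfspace along the sequence.

\begin{theorem}\label{thm:features}
Under the conditions of Theorem \ref{thm:tree}, the vector $\varphi_t$ has at most $e^{CL}$ entries and is computed in $(Te^{L})^{C}$ operations. For every unit vector $w$, there is a random vector $\beta$ with $|\beta|\le e^{CL}$ such that $|\ip{\beta}{\varphi_t}|\le1$ for all $t$, and
\begin{equation}\label{eq:approx}
\E\sum_{t:\,|\ip{w}{x_t}|\ge\gamma}\big|\ip{\beta}{\varphi_t}-\sign\ip{w}{x_t}\big|\le4\varepsilon T+e^{CL}.
\end{equation}
\end{theorem}

The vector $\beta$ depends on the whole sequence. This is harmless, since gradient descent competes with every vector in hindsight. To handle arbitrary horizons and adaptive adversaries, we restart Algorithm \ref{alg:rgd} every $e^{CL}$ rounds, and we replay the current epoch with fresh randomness before each prediction. This gives our main result.

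\begin{theorem}\label{thm:regret}
Under Assumption \ref{ass}, there is a randomized learner that uses $e^{CL}$ operations per round and satisfies, for every $T$ and every adaptive adversary,
\[
\E\big[\#\{t\le T:\widehat y_t\ne y_t\}-\opt_\gamma\big]\le3\varepsilon T+e^{CL},
\qquad L=n^{4/5}\varepsilon^{-2}(\log n)^2\log(1/\gamma).
\]
\end{theorem}

\begin{remark}
Fix $\varepsilon$. By \eqref{eq:cube}, the cost on the cube is $2^{\widetilde O(n^{4/5})}$ for polynomial weights, and it is $2^{o(n)}$ whenever $\log W=o(n^{1/5}/\log^2n)$. The usual online-to-batch conversion gives the same bounds for agnostic learning under any distribution. For polynomial weights, this improves the $2^{O(n/\log\log n)}$ bound of Esfandiari and Hajiaghayi (2026). Their theorem, however, allows arbitrary weights and much larger compositions.
\end{remark}

\subsection{Extension to contextual bandits}

Suppose now that there are $m$ actions. The contexts $x_t$ and the cost vectors $c_t\in[0,1]^m$ are arbitrary but fixed in advance. The learner sees $x_t$, chooses an action $a_t$, and observes only $c_t(a_t)$. We compare it with the policies
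\[
\pi(x)=\Pi\big(\sign\ip{w_1}{x},\ldots,\sign\ip{w_q}{x}\big),
\]
where the $w_j$ are unit vectors and $\Pi:\{-1,1\}^q\to\{1,\ldots,m\}$ is any map. A linear policy, which maximizes one of $m$ linear scores, has this form with $q=\binom m2$. Earlier algorithms for adversarial contexts enumerate the policies (Auer et al., 2002), call an oracle under further assumptions (Syrgkanis et al., 2016), or are efficient for a surrogate loss (Foster and Krishnamurthy, 2018).

\begin{theorem}\label{thm:bandit}
Under Assumption \ref{ass}, let $q\le n$ and $m\le2^n$. There is a randomized learner that uses $m^Ce^{CqL}$ operations per round and satisfies, for every $T$ and every policy $\pi$ as above,
\[
\E\sum_{t\le T}c_t(a_t)\le\sum_{t\le T}c_t(\pi(x_t))+\#\Big\{t\le T:\min_j|\ip{w_j}{x_t}|<\gamma\Big\}+4q\varepsilon T+m^2e^{CqL}.
\]
\end{theorem}

With $m=2$, Theorem \ref{thm:bandit} also covers agnostic online learning of intersections, and of all other Boolean functions, of $q$ halfspaces.

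\subsection{Discussion of the tuning parameters}

The exponent $4/5$ comes from three requirements. A failed test lowers the log-volume by order $\lambda$, so the logarithm of the size of the tree is about $n/\lambda$. The logarithm of the number of guesses is about $1/\tau$. Finally, the leading term of our variance bound for the correction is $\tau^3\lambda^2n^2$, and it must stay bounded. Setting $n/\lambda=1/\tau$ and $\tau^3\lambda^2n^2=1$ gives our choices of $\lambda$ and $\tau$. The constants are large, and the result concerns asymptotic complexity only.

\section{Conclusion}\label{sec:conclusion}

We showed that halfspaces with inverse-polynomial margin can be learned from adversarial points and adversarial labels in time $2^{\widetilde O(n^{4/5})}$, at any fixed accuracy. The features adapt to the unlabeled sequence, and so they escape the exponential lower bound for fixed features.

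Two questions remain. Our exponent is linear in $\log(1/\gamma)$, so the result does not cover all halfspaces on the cube, some of which need weights $2^{\Theta(n\log n)}$. We also have no evidence that $4/5$ is the best exponent.

\appendix
\section{Proofs}

Throughout, $n_0$ is taken large enough for the numerical inequalities that we use. In particular, $16\log n\le\lambda/16$, $\tau K\le1/2$, and $S\le n^{1/10}$.

\subsection{Proof of Theorem \ref{thm:tree}}

\textbf{Part (i).} Block sizes double every $n^2$ blocks, so a node has at most $1+n^2(1+\log_2T)\le n^7$ blocks. A block creates at most $2n^6+2\ell e^k\le n^7e^k$ tests of grade $k$. Hence a node has at most $n^{15k}$ children of grade $k$. Name each child by its grade and its order of creation within that grade. An integer $h$ has at most $2^h$ compositions, so there are at most $2^hn^{15h}\le n^{16h}$ possible names at level $h$. Summing over $h\le H$ proves (i).

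\medskip\noindent
\textbf{Part (ii).} Consider the child \eqref{eq:child}. From $\log(r/n)\le r/n-1$, we get
\[
(n/r)^n\ge\exp\{(\tr Q+k\lambda)/2\}.
\]
From $\log(1-a)\ge-a-a^2$ for $|a|\le1/2$, we get $\det(I-Q/2)\ge\exp(-\tr Q/2-1/4)$. Since $(1-1/n)^n\ge1/4$,
\[
\det A'\ge\tfrac14e^{k\lambda/2-1/4}\det A\ge e^{k\lambda/4}\det A.
\]
Thus an ellipsoid at level $h$ has at most $e^{-h\lambda/8}$ times the volume of the root ellipsoid, which is the ball of radius $2$.

The tree and its active tests just before round $t$ are independent of $\zeta_t$. Given them, $z_t$ is uniform in a ball of radius $\gamma/2$. It is discarded only if it lies in an ellipsoid of level above $H$. This has probability at most
\[
(4/\gamma)^n\sum_{h>H}n^{16h}e^{-h\lambda/8}\le(4/\gamma)^n\sum_{h>H}e^{-h\lambda/16}\le(4/\gamma)^ne^{-H\lambda/16}\le2^{-n}.
\]

\medskip\noindent
\textbf{Part (iii).} We first show that \eqref{eq:R1} holds for every complete block. Consider a block of size $N$. After $j$ points, put $X=\Gamma-j\lambda^2\mathrm{Id}$, and let $X_+$ be its positive part. Take $X$ at the start of a segment, and let $\Delta$ be its increment during that segment. Each point accepted in the segment satisfies $\ip{\Phi(u)}{Q_l}^2\le\lambda^2$ for all vectors $Q_l$ of an eigenbasis of $X$. Therefore $\ip{X_+}{\Delta}\le0$. This also holds in the first segment, where $X=0$.

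The norm $\|X_+\|_F$ is the distance from $X$ to the cone of negative semidefinite operators, and $X-X_+$ belongs to that cone. Hence
\[
\|(X+\Delta)_+\|_F^2\le\|X_++\Delta\|_F^2\le\|X_+\|_F^2+\|\Delta\|_F^2.
\]
Since $\|\Phi(u)\|_F^2\le n^2$ and $\|\mathrm{Id}\|_F\le n$, we have
\[
\|\Delta\|_F\le Nn^{-4}(n^2+\lambda^2n)\le2N/n^2.
\]
Summing over the $n^4$ segments gives $\|X_+\|_F\le2N$ at the end of the block. So $\Gamma/N\preceq(\lambda^2+2)\mathrm{Id}$, which implies \eqref{eq:R1}.

For \eqref{eq:R2}, condition on $z_1,\ldots,z_T$, so that only the coins are random. Fix rounds $t_0,t$ and a grade $k\le n$. Consider the block, if any, whose first point is accepted in round $t_0$. Its matrix $A$ and size $N$ are determined before any of its coins is tossed, and hence so is $u=A^{1/2}z_t$. Call a point $u'$ of the block a \emph{neighbor} if $|\ip{u}{u'}|\ge kK$.

Each neighbor receives a fresh coin of grade $k$ after it is accepted. So the probability that $\lceil Ne^{-k}\rceil$ neighbors arrive and the coins of these first neighbors all fail is at most $e^{-\ell}=T^{-12}$. By the Chernoff bound, the cap in rule (b) causes a success of grade $k$ to be ignored in this block with probability at most $e^{-\ell/3}=T^{-4}$. Both events are impossible if $\ell e^k\ge N$. By a union bound, none of these events occurs, except with probability $nT^{-10}+nT^{-3}\le2T^{-2}$.

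Suppose that none occurs. A point $u$ with at least $Ne^{-k}$ neighbors already in the block then meets an active test of grade $k$ created by some neighbor $u'$. It fails that test, because
\[
\ip{\Phi(u)}{u'u'^\top/|u'|^2}\ge k^2K^2/n-1=2k^2\lambda-1\ge k\lambda.
\]
So every accepted point has fewer than $Ne^{-k}$ earlier neighbors. Counting ordered pairs, including the diagonal, gives
\[
\PP_b(|\ip{u}{u'}|\ge kK)\le2e^{-k}+1/N.
\]
The left side is zero unless $k\le n/K\le n^{2/5}$, and in that case $1/N\le e^{-k}$. This proves \eqref{eq:R2}. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:debias}}

We begin with three consequences of regularity. Let $u,u'$ be independent draws from the block, and put $\rho=\ip{u}{u'}$. By \eqref{eq:R2} and $\tau K\le1/2$,
\begin{equation}\label{eq:mom}
\E_b|\rho|^je^{\tau|\rho|}\le\sum_{k\ge0}3e^{-k}\{(k+1)K\}^je^{(k+1)/2}\le CK^j\qquad(j\le4).
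\end{equation}
Next, every complex function $f$ satisfies
\begin{equation}\label{eq:dual}
\|\E_b f(u)\Phi(u)\|_F^2\le2\lambda^2\,\E_b|f|^2,\qquad |P\,\E_b f(u)u|^2\le2\,\E_b|f|^2.
\end{equation}
To see this, treat the real and imaginary parts separately, pair with a unit matrix or vector, and apply the Cauchy--Schwarz inequality with \eqref{eq:R1} or the definition of $P$. Finally, taking $f=1$ gives $\|\E_buu^\top-I\|_F^2\le2\lambda^2$, so $I-P$ has rank at most $2\lambda^2$.

\medskip\noindent
\textbf{The error of a centered guess.} Let $\vartheta=\theta+\sqrt\tau\,\xi$ with $\xi\sim N(0,I)$. Write $F=F(\vartheta)$ and $G=G(\vartheta)$, and put $R=(1-\tau)G-\ii\sqrt\tau\,\xi F$. When $F\ne0$, we have $\Imag(R/F)=(1-\tau)\Imag(G/F)-\sqrt\tau\,\xi$, and therefore
\begin{equation}\label{eq:error}
\mathcal D_b(\vartheta)-\theta=\sqrt\tau(I-P)\xi-P\Imag(R/F).
\end{equation}
We compute the means and variances of $F$ and $R$ over $\xi$. Define
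\[
a(u)=e^{\ii\ip{\theta}{u}},\qquad e_u=e^{\ii\sqrt\tau\ip{\xi}{u}+\tau|u|^2/2},\qquad r_u=\{(1-\tau)u-\ii\sqrt\tau\,\xi\}e_u,
\]
so that $F=\E_b\,a(u)e_u$ and $R=\E_b\,a(u)r_u$. For a polynomial $p$ and a real vector $v$, we have $\E_\xi e^{\ii\ip{v}{\xi}}p(\xi)=e^{-|v|^2/2}\E_\xi p(\xi+\ii v)$. This identity gives
\[
\E_\xi e_u=1,\qquad \E_\xi r_u=u,\qquad \E_\xi e_u\overline{e_{u'}}=e^{\tau\rho},
\]
and
\[
\E_\xi\, r_u^\top\overline{r_{u'}}=e^{\tau\rho}\{\ip{u-\tau u'}{u'-\tau u}+\tau n\}=e^{\tau\rho}\{(1+\tau^2)\rho+\tau(\kappa-\rho^2)\},
\]
where $\kappa=\ip{\Phi(u)}{\Phi(u')}=\rho^2-|u|^2-|u'|^2+n$.

For a real symmetric kernel $h(u,u')$, write $\mathcal Q[h]=\E_b\,a(u)\overline{a(u')}h(u,u')$. This is a real number, and $|\mathcal Q[h]|\le\E_b|h|$. We have $\E_\xi F=\E_ba$ and, by \eqref{eq:mom},
\begin{equation}\label{eq:varF}
\E_\xi|F-\E_\xi F|^2=\mathcal Q[e^{\tau\rho}-1]\le\tau\,\E_b|\rho|e^{\tau|\rho|}\le Cn^{-1/5}.
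\end{equation}
Likewise, $\E_\xi R=\E_b\,a(u)u$, and
\begin{equation}\label{eq:varR}
\E_\xi|R-\E_\xi R|^2=\tau\mathcal Q[\kappa e^{\tau\rho}]+\tau^2\mathcal Q[\rho e^{\tau\rho}]+\mathcal Q\big[\rho\{(1-\tau\rho)e^{\tau\rho}-1\}\big].
\end{equation}

The last term of \eqref{eq:varR} is nonpositive. Indeed, $(1-x)e^x-1=-\sum_{j\ge2}(j-1)x^j/j!$, and $\mathcal Q[\rho^j]=\|\E_b\,a(u)u^{\otimes j}\|_F^2\ge0$. The middle term is at most $C\tau^2K$ by \eqref{eq:mom}. For the first term, \eqref{eq:dual} gives
\[
\mathcal Q[\kappa]=\|\E_b\,a\Phi\|_F^2\le2\lambda^2,\qquad
\mathcal Q[\kappa\rho]=\sum_{j=1}^n\|\E_b\,au_j\Phi\|_F^2\le2\lambda^2n.
\]
Since $|\kappa|\le\rho^2+n$, $n\le K^2$, and $|e^x-1-x|\le x^2e^{|x|}$, the bound \eqref{eq:mom} also gives
\[
\mathcal Q[\kappa(e^{\tau\rho}-1-\tau\rho)]\le C\tau^2K^4.
\]
Altogether,
\[
\E_\xi|R-\E_\xi R|^2\le2\tau\lambda^2+2\tau^2\lambda^2n+C\tau^3K^4+C\tau^2K\le C,
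\]
because $\tau^3K^4=4$ and the other three terms tend to zero.

By \eqref{eq:dual}, $|P\E_\xi R|^2\le2$, so $\E_\xi|PR|^2\le C$. Also, $\E_\xi\,\tau|(I-P)\xi|^2\le2\tau\lambda^2\le1$. By \eqref{eq:varF} and Markov's inequality, if $C_0$ and $C'$ are large constants, then each of the events
\[
|F|\ge\alpha/2,\qquad |PR|\le C',\qquad \sqrt\tau|(I-P)\xi|\le3
\]
fails with probability at most $1/6$. When all three hold, the error \eqref{eq:error} has norm at most $3+2C'/\alpha$. Since $\alpha\le 1$, this is at most $C_0/\alpha$ for $C_0\ge3+2C'$.

\medskip\noindent
\textbf{Changing the center.} Let $\mathcal E=\{\vartheta:|\mathcal D_b(\vartheta)-\theta|\le C_0/\alpha\}$, $\nu_1=N(\theta,\tau I)$, and $\nu_0=N(\theta_0,\tau I)$. We have shown that $\nu_1(\mathcal E)\ge1/2$. The Cauchy--Schwarz inequality gives
\[
\tfrac14\le\nu_1(\mathcal E)^2\le\nu_0(\mathcal E)\int\Big(\frac{d\nu_1}{d\nu_0}\Big)^2d\nu_0=\nu_0(\mathcal E)\,e^{|\theta-\theta_0|^2/\tau},
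\]
as required. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:features}}

By Theorem \ref{thm:tree}(i), the number of features is at most
\[
2n^{16H}\cdot n^7\cdot(J+1)\big(n^7S\lceil4ne^{S^2/\tau}\rceil\big)^J\cdot(n+2)^D.
\]
Its logarithm is at most $C(H\log n+JS^2/\tau+D\log n)\le CL$. Each feature needs at most $J$ evaluations of \eqref{eq:debias}, each on at most $T$ points. Routing needs at most $n^{C}T$ test evaluations at each of at most $H+1$ nodes. This proves the bound on the running time.

Fix $w$. We construct $\beta$ one node at a time. Condition on the perturbations and the coins. These determine the tree and its blocks, and they are independent of the lists $\mathcal G_j$. If some complete block is not regular, set $\beta=0$. Otherwise, proceed as follows.

\medskip\noindent
\textbf{Choosing the scripts.} At a node with matrix $A$, put $w'=A^{-1/2}w$. Then $\ip{w'}{u}=\ip{w}{z}$ and $|w'|\le2$. We go through the complete blocks in order and maintain a script of some length $j$ such that
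\begin{equation}\label{eq:inv}
|w'-\widehat w_j|\le\sigma_j.
\end{equation}
The empty script has this property. Call the current block $b$ \emph{crowded} if $j<J$ and more than an $\varepsilon$ fraction of its points satisfy $|\ip{w'}{u}|<\sigma_j/S$. The script changes only at crowded blocks.

Suppose that $b$ is crowded, and put $Z=\ip{w'}{u}/\sigma_j$. When $|Z|\le1/S$, we have
\[
\Big|\frac1S\sum_{s=0}^{S-1}e^{\ii sZ}\Big|^2\ge\cos^2(1/2)\ge\frac34.
\]
Averaging over the block and expanding the square, we obtain
\[
\frac{3\varepsilon}4\le\frac1S\Big(1+2\sum_{s=1}^{S-1}|\E_be^{\ii sZ}|\Big).
\]
If $|\E_be^{\ii sZ}|<2C_0/s$ for all these $s$, the right side would be at most $\{1+4C_0(1+\log S)\}/S\le2\varepsilon/3$. Hence some $s<S$ satisfies $|\E_be^{\ii sZ}|\ge2C_0/s$. Take the smallest such $s$, and apply Theorem \ref{thm:debias} with
\[
\theta=sw'/\sigma_j,\qquad\theta_0=s\widehat w_j/\sigma_j,\qquad\alpha=2C_0/s\ge C_0n^{-1/10}.
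\]
By \eqref{eq:inv}, $|\theta-\theta_0|\le S$. The quantities $b$, $s$ and $\widehat w_j$ depend on the lists only through $\mathcal G_1,\ldots,\mathcal G_j$. Thus, with conditional probability at least $1-e^{-n}$, the list $\mathcal G_{j+1}$ contains a vector $g$ with
\[
|\mathcal D_b(\theta_0+g)-\theta|\le C_0/\alpha=s/2.
\]
Append $(b,s,g)$ to the script, using the first such $g$. By \eqref{eq:script}, $|w'-\widehat w_{j+1}|\le\sigma_j/2=\sigma_{j+1}$, so \eqref{eq:inv} is preserved. If there is no such $g$, we abandon the node. A node is abandoned with probability at most $Je^{-n}$. Otherwise, it has at most $J$ crowded blocks.

\medskip\noindent
\textbf{Choosing the coefficients.} Let $\delta=1/(3S\sqrt n)$. There is a polynomial $p$ of degree at most $D$ such that $|p|\le1$ on $[-1,1]$ and $|p(x)-\sign x|\le\varepsilon$ for $\delta\le|x|\le1$. We recall the construction of Diakonikolas et al. (2010). Jackson's theorem gives a polynomial of degree $O(1/\delta)$ within $1/4$ of $\max(-1,\min(1,x/\delta))$ on $[-1,1]$. Multiply it by $4/5$. Then apply the polynomial that maps $y$ to the mean of the majority of an odd number $O(\log n)$ of independent signs of mean $y$. Hoeffding's inequality gives the required accuracy.

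Consider a complete block that is not crowded, at a node that is not abandoned. The current script uses only earlier blocks. With $v=(w'-\widehat w_j)/\sigma_j$ and $\psi$ from \eqref{eq:psi}, define on this block
\[
f=p\big(\ip{(1,v)}{\psi}\big).
\]
This is a linear combination of the features that belong to this block and this script. Let $\beta$ consist of these coefficients for all such blocks, with zeros elsewhere. Then $\ip{\beta}{\varphi_t}$ equals $f$ on these blocks and is zero in all other rounds.

The Chebyshev coefficients of $p$ are at most $2$ in absolute value, and the absolute coefficients of the $l$th Chebyshev polynomial sum to at most $3^l$. Since $|v|\le1$, each block therefore contributes at most $3^{D+1}(1+\sqrt n)^D$ to the $\ell_1$ norm of $\beta$. So $|\beta|\le e^{CL}$. Moreover, $|\ip{v}{u}|\le\sqrt n$, so the argument of $p$ lies in $[-1,1]$ and $|f|\le1$.

\medskip\noindent
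\textbf{The approximation error.} If no clipping occurs in \eqref{eq:psi}, the argument of $p$ equals $\ip{w'}{u}/(3\sigma_j\sqrt n)$. If clipping occurs, the argument has the sign of $\ip{w'}{u}$ and absolute value at least $1/3$. In both cases,
\begin{equation}\label{eq:good}
|\ip{w'}{u}|\ge\sigma_j/S\quad\text{implies}\quad|f-\sign\ip{w'}{u}|\le\varepsilon.
\end{equation}
Now take a round with $|\ip{w}{x_t}|\ge\gamma$. Then $\ip{w}{z_t}$ has the sign of $\ip{w}{x_t}$, and its absolute value is at least $\gamma/2\ge\sigma_J$. So the premise of \eqref{eq:good} holds in every such round if $j=J$. If $j<J$, it fails on at most an $\varepsilon$ fraction of the block, because the block is not crowded. Hence these blocks contribute at most $3\varepsilon T$ to \eqref{eq:approx}.

Each remaining round contributes at most $1$. Discarded points, the event that some block is irregular, and abandoned nodes account for at most $(2^{-n}+2T^{-2}+Je^{-n})T$ rounds in expectation. The other remaining rounds lie in crowded or incomplete blocks, and there are at most $J+1$ of these at each node.

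Suppose that a node accepts $T'$ points in total. Its blocks with $b<n^2$ have at most $N_0$ points. A block with $b\ge n^2$ has at most twice as many points as each of the $n^2$ complete blocks before it, and so at most $2T'/n^2$ points. Summing over the nodes, the crowded and incomplete blocks contain at most
\[
(J+1)\big(2n^{16H}N_0+2T/n^2\big)
\]
points. Since $J\le n+3$, we have $2^{-n}+Je^{-n}+2(J+1)/n^2\le\varepsilon$. The terms that do not grow with $T$ are at most $e^{CL}$. This proves \eqref{eq:approx}. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:regret}}

Let $T_0=\lceil e^{C_2L}\rceil$ for a large constant $C_2$. Assumption \ref{ass} gives $n\le T_0\le\exp(n^4)$. First fix a labeled sequence of length $T_0$. Let $w$ attain $\opt_\gamma$, and take $\beta$ from Theorem \ref{thm:features}. Step 4 of Algorithm \ref{alg:rgd} is online gradient descent (Zinkevich, 2003). With $\eta=T_0^{-1/2}$, expanding $|\beta_{t+1}-\beta|^2$ and using convexity gives, for every realization of the features,
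\[
\sum_t|\ip{\beta_t}{\varphi_t}-y_t|-\sum_t|\ip{\beta}{\varphi_t}-y_t|\le\frac{|\beta|^2}{2\eta}+\frac\eta2\sum_t|\varphi_t|^2\le e^{CL}\sqrt{T_0}.
\]
Given the features, the probability of a mistake in round $t$ is at most $|\ip{\beta_t}{\varphi_t}-y_t|/2$. If $y_t\ip{w}{x_t}<\gamma$, then $|\ip{\beta}{\varphi_t}-y_t|\le2$. In all other rounds, $y_t=\sign\ip{w}{x_t}$ and \eqref{eq:approx} applies. Let $\mu_t$ be the probability of a mistake in round $t$, taken over all internal randomness. For large $C_2$,
\begin{equation}\label{eq:epoch}
\sum_{t\le T_0}\mu_t\le\opt_\gamma+2\varepsilon T_0+e^{CL}\sqrt{T_0}\le\opt_\gamma+3\varepsilon T_0.
\end{equation}

Each $\mu_t$ is a deterministic function of the first $t$ labeled points, and \eqref{eq:epoch} holds for every sequence. We now use the standard resampling argument (Cesa-Bianchi and Lugosi, 2006, Chapter 4). In each round, the learner reruns the algorithm on the observed part of the sequence with fresh randomness, and it outputs the last prediction. Given the past and $(x_t,y_t)$, it errs with probability exactly $\mu_t$. So \eqref{eq:epoch} bounds the expected regret against an adaptive adversary. The replay multiplies the running time by at most $T_0$.

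For general $T$, restart every $T_0$ rounds. The optima of the separate epochs sum to at most the optimum of the whole sequence, and the last incomplete epoch costs at most $T_0$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:bandit}}

Use epochs of length $T_0=\lceil m^2e^{C_2qL}\rceil$, which is at most $\exp(n^4)$, and consider one complete epoch. Apply Theorem \ref{thm:features} to each $w_j$ to obtain $\beta^{(j)}$, and put $f_{jt}=\ip{\beta^{(j)}}{\varphi_t}\in[-1,1]$. The numbers
\[
p_t^*(a)=\sum_{y\in\{-1,1\}^q:\,\Pi(y)=a}\ \prod_{j=1}^q\frac{1+y_jf_{jt}}2,\qquad a=1,\ldots,m,
\]
form a probability vector. It is the law of $\Pi$ applied to independent signs with means $f_{jt}$, so
\begin{equation}\label{eq:tv}
\ip{c_t}{p_t^*}\le c_t(\pi(x_t))+\frac12\sum_j|f_{jt}-\sign\ip{w_j}{x_t}|.
\end{equation}
With $\chi_t=(1,\varphi_t)^{\otimes q}$, we have $p_t^*=M^*\chi_t$ for a single matrix $M^*$. Both $\|M^*\|_F$ and $|\chi_t|$ are at most $e^{CqL}$.

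The learner starts from the matrix $M=0$. In round $t$, it projects $M$ onto the convex set of matrices $M'$ for which $M'\chi_t$ is a probability vector. Explicitly, it replaces $M$ by
\[
M+(p_t-M\chi_t)\chi_t^\top/|\chi_t|^2,
\]
where $p_t$ is the Euclidean projection of $M\chi_t$ onto the simplex. It draws $a_t$ from $\bar p_t=(1-\varepsilon)p_t+\varepsilon/m$. It then forms the estimate $\widehat c_t(a)=c_t(a)\mathbf 1\{a=a_t\}/\bar p_t(a)$ and subtracts $\eta\,\widehat c_t\chi_t^\top$ from $M$.

The matrix $M^*$ belongs to each of these convex sets, so the projections do not increase the distance to $M^*$. Since $|\widehat c_t|\le m/\varepsilon$, expanding the squared distance with $\eta=\varepsilon/(m\sqrt{T_0})$ gives
\[
\sum_t\ip{\widehat c_t}{p_t-p_t^*}\le(m/\varepsilon)e^{CqL}\sqrt{T_0}.
\]
The features and $M^*$ do not depend on the actions. Conditionally on them and on the earlier actions, $\widehat c_t$ has mean $c_t$. So the same bound holds for $\E\sum_t\ip{c_t}{p_t-p_t^*}$. Playing $\bar p_t$ in place of $p_t$ costs at most $\varepsilon T_0$.

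We use \eqref{eq:tv} and \eqref{eq:approx} in the rounds where all $q$ margins are at least $\gamma$, and $\ip{c_t}{p^*_t}\le1$ in the others. Beyond the cost of $\pi$ and the number of rounds with a small margin, the expected cost of the epoch is then at most
\[
(2q+1)\varepsilon T_0+qe^{CL}+(m/\varepsilon)e^{CqL}\sqrt{T_0}\le4q\varepsilon T_0
\]
for large $C_2$. Summing over the complete epochs and adding $T_0$ for the last one completes the proof. \hfill$\blacksquare$

\end{document}
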